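\documentclass{amsart}

\usepackage{amsmath, amsthm, amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\numberwithin{equation}{section}

\newcommand{\CC}{\mathcal C}
\newcommand{\CN}{\mathcal C_{\mathbf N}}
\newcommand{\HH}{\mathbb H}
\newcommand{\BB}{\mathbb B^2}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\PU}{\mathrm{PU}(2,1)}

\begin{document}

\title[Curvature operator of Veech fibrations]
{The Curvature Operator of Veech Fibrations and New Negatively Curved K\"ahler Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\CC\to V$ be the family of Riemann surfaces over a Teichm\"uller curve generated by an abelian differential of genus $g>1$. Compactify it by stable curves and give the singular fibers orbifold weights. We prove that for all large weights this orbifold has a K\"ahler metric with non-positive curvature operator and negative sectional curvature. For infinitely many Teichm\"uller curves the weights can be chosen so that it has smooth finite covers. As an application we find compact K\"ahler surfaces of negative sectional curvature whose universal covers have no equivariant holomorphic map of rank two to the ball $\BB$. They are therefore not of Mostow--Siu type, and they have no map of non-zero degree to a ball quotient.
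\end{abstract}

\maketitle

\section{Introduction}
Let $Y$ be a compact K\"ahler manifold of negative sectional curvature and of complex dimension at least two. The classical examples are the quotients of the ball. Mostow and Siu \cite{MS} found the first surfaces that are not of this kind. Deraux \cite{De} found a threefold, and Stover and Toledo \cite{ST}, using a metric of Zheng \cite{Z1}, found examples in every dimension. Guenancia and Hamenst\"adt \cite{GH} showed that some of the latter have negatively curved K\"ahler--Einstein metrics. In all of these cases the universal cover has an equivariant holomorphic map to the ball which is locally a branched covering. Zheng \cite{Z2} obtained further surfaces from line arrangements and the Deligne--Mostow construction. To our knowledge, every construction in the literature starts from a complex hyperbolic metric, possibly with cone singularities.

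Teichm\"uller theory is a second source of negative K\"ahler curvature, although a non-compact one. The Weil--Petersson metric has negative sectional curvature by Tromba \cite{Tr} and Wolpert \cite{Wo}. Wu \cite{Wu} proved that its curvature operator is non-positive and has the smallest kernel that a K\"ahler metric allows. These properties need not pass to complex submanifolds, so they do not directly produce other examples. In this paper we obtain them for compact surfaces built from Teichm\"uller curves, using a different metric.

We need some terminology; details are in section \ref{prelim}. A \textsl{Veech surface} $(X,\varphi)$ is a closed Riemann surface of genus $g>1$ with an abelian differential whose affine group is a lattice \cite{Ve}. Besides the square-tiled surfaces there are several infinite non-arithmetic families \cite{Ve,Mc,BM}. A Veech surface generates a Teichm\"uller curve. A finite cover $V$ of this curve carries a family of Riemann surfaces $\pi:\CC\to V$, which we call a \textsl{Veech fibration}, following Freedman and Lucas \cite{FL}. Over each cusp $c$ of $V$ we add the stable fiber with an orbifold weight $N_c$. This gives a compact orbifold $\CN$ of complex dimension two, where $\mathbf N=(N_c)$. We call $(X,\varphi)$ \textsl{balanced} if any two parallel cylinders on it have the same modulus.

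Our first result is the following.

\begin{theorem}\label{main}
Let $\CC\to V$ be any Veech fibration. If all the weights $N_c$ are sufficiently large, then $\CN$ has an orbifold K\"ahler metric such that\\
(1) its curvature operator is non-positive;\\
(2) the kernel of the curvature operator consists exactly of the $2$-vectors $A$ with $\mathbf J A=-A$, where $\mathbf J$ is the complex structure.\\
In particular the sectional curvature is negative. If $(X,\varphi)$ is balanced, there are arbitrarily large weights for which $\CN$ is finitely covered by a smooth projective surface.
\end{theorem}

The double regular $n$-gons with $n\geq5$ odd are balanced \cite{Ve}. So are all Galois covers of a torus of genus $g>1$ that are branched over one point. By Siu's theorem \cite{Siu} the smooth surfaces in theorem \ref{main} are strongly rigid. Orbifolds like $\CN$ go back to Bogomolov and Katzarkov \cite{BK}; see also \cite{EF}. The coarse geometry of $\pi_1(\CC)$ and of its quotients is studied in \cite{DDLS,MaS}.

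The idea of the proof is the following. The surface $\CC$ has natural local coordinates $(\tau,z)$, and for $\eps>0$ the function $-\log(\Im\tau-\eps(\Im z)^2)$ is a potential for a complex hyperbolic metric. This metric is not globally defined, but the terms of order $0$ and $1$ of its expansion in $\eps$ are. We show that the term of order $2$ only has to satisfy a linear differential inequality along the fibers, and the zeros of $\varphi$ make that inequality solvable. We then close the metric up at the cusps with two explicit models.

In the second part of the paper we show that the construction gives manifolds which are not branched over the ball $\BB$.

\begin{theorem}\label{noball}
There are infinitely many smooth projective surfaces $Y$ with a K\"ahler metric as in theorem \ref{main} and with the following property. For every homomorphism $\rho:\pi_1(Y)\to\PU$, every $\rho$-equivariant holomorphic map $\widetilde Y\to\BB$ has complex rank at most one. Consequently every continuous map from $Y$ to a closed complex hyperbolic surface has degree zero.
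\end{theorem}

\noindent Here $\rho$ need not be discrete, and no condition is imposed on the ramification.

\subsection*{Plan of the paper.} Section \ref{prelim} fixes the curvature conventions and describes $\CN$. In section \ref{models} we compute the curvature operator of four local models. In section \ref{global} we glue these models and prove theorem \ref{main}. Theorem \ref{noball} is proved in section \ref{maps}.

\section{Notations and Preliminaries}\label{prelim}

\subsection{The curvature operator}
We write $dd^c=i\partial\bar\partial$. For a K\"ahler metric $g_{i\bar j}=\Phi_{i\bar j}$ and a Hermitian matrix $\xi$, set
\[
R_{i\bar jk\bar l}=\Phi_{i\bar jk\bar l}-g^{p\bar q}\Phi_{ik\bar q}\Phi_{p\bar j\bar l},\qquad
R(\xi)=R_{i\bar jk\bar l}\,\xi^{i\bar j}\xi^{k\bar l}.
\]
The sign is that of \cite{Wu}, so $R>0$ for the hyperbolic plane. The Riemannian curvature operator vanishes on the $\mathbf J$-anti-invariant $2$-vectors. The $\mathbf J$-invariant ones correspond to Hermitian matrices, and on them it is a negative multiple of $R$.

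\begin{definition}
A closed $(1,1)$-form is \textsl{negatively curved} at a point if it is a K\"ahler form there and $R(\xi)>0$ for every Hermitian $\xi\neq0$.
\end{definition}

This is Siu's very strong negativity, and it is equivalent to (1) and (2) of theorem \ref{main}. It implies negative sectional curvature, because a non-zero decomposable $2$-vector is never anti-invariant. In dimension two we put $a=\xi^{1\bar1}$, $b=\xi^{2\bar2}$ and $c=\xi^{1\bar2}$. Then
\begin{equation}\label{form}
\begin{split}
R(\xi)={}&R_{1\bar11\bar1}a^2+R_{2\bar22\bar2}b^2+2R_{1\bar12\bar2}(ab+|c|^2)\\
&+2\Re(R_{1\bar21\bar2}c^2)+4a\Re(R_{1\bar11\bar2}c)+4b\Re(R_{1\bar22\bar2}c).
\end{split}
\end{equation}

\subsection{Veech fibrations}
For the standard facts in the rest of this section see \cite{Ve,Mo,FL}. Let $\Gamma$ be a subgroup of finite index in the group of orientation preserving affine maps of $(X,\varphi)$. Each cusp of $\Gamma$ corresponds to a direction in which $X$ is a union of cylinders. We assume that $\Gamma$ is torsion free, that it fixes every zero of $\varphi$, and that each cusp subgroup is generated by a product of powers of the Dehn twists in these cylinders. For example, the affine maps that fix the zeros and act trivially on $H_1(X,\ZZ/3)$ form such a group.

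For $\tau$ in the upper half plane $\HH$, give $X$ the complex structure for which $\Re\varphi+\tau\Im\varphi$ is holomorphic. The quotient of this family by $\Gamma$ is the Veech fibration $\pi:\CC\to V=\HH/\Gamma$. The zeros of $\varphi$ sweep out a union $Z$ of disjoint sections.

A local primitive $z$ of $\Re\varphi+\tau\Im\varphi$ of the form $z=\int\Re\varphi+\tau\int\Im\varphi$ gives holomorphic coordinates $(\tau,z)$ on $\CC\setminus Z$. The coordinate changes are compositions of the maps
\begin{equation}\label{changes}
(\tau,z)\mapsto(\tau,\,z+s+s'\tau),\qquad (\tau,z)\mapsto\Big(\frac{p\tau+q}{p'\tau+q'},\frac{z}{p'\tau+q'}\Big),
\end{equation}
with real coefficients and $pq'-qp'=1$. Near a zero of order $k-1\geq1$ there are coordinates $(\tau,\zeta)$ with $z=\zeta^k$. Throughout the paper
\[
y=\Im\tau,\qquad v=\Im z,\qquad \Delta=4\partial_z\partial_{\bar z},\qquad \Box=y\,\partial_z\partial_{\bar z}.
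\]
The operator $\Box$ and the forms
\[
\omega_V=dd^c(-\log y),\qquad \theta=dd^c(v^2/y)
\]
are invariant under (\ref{changes}); indeed $\theta=\Re\varphi\wedge\Im\varphi$. Both forms are smooth on $\CC$. We will use twice that the $(2,0)$-part of the hyperbolic Hessian of $1/y$ vanishes:
\begin{equation}\label{hess}
(1/y)_{\tau\tau}-(\log y^{-2})_\tau\,(1/y)_\tau=0.
\end{equation}

\subsection{The cusps and the orbifold}\label{cusps}
At a cusp we choose the coordinates so that the cylinders are horizontal and the cusp subgroup is generated by $\tau\mapsto\tau+1$. The regions $\{y>2\}$ of the different cusps are then disjoint. Put $t=e^{2\pi i\tau}$.

Attach half-infinite cylinders to the graph of horizontal saddle connections. This gives a punctured Riemann surface $\Sigma$, and every component of $\Sigma$ contains a zero. Let $x$ be the flat distance to the graph. If $z$ is based on the graph then $x=|v|$, so $x^2$ is smooth on $\Sigma$. For each $L$, and for $y$ large, the part of $\CC$ within distance $L$ of the graph is the holomorphic product of $\{x\le L\}\subset\Sigma$ with a punctured $t$-disc.

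A horizontal cylinder $e$ has circumference $w_e$ and height $h_ey$, and $n_e=h_e/w_e$ is the exponent of its Dehn twist. Let $x_1,x_2$ be the distances to its two boundary circles. They are pluriharmonic, and
\begin{equation}\label{x1x2}
x_1+x_2=h_ey,\qquad x_1x_2/y=h_ex_i-x_i^2/y\quad(i=1,2).
\end{equation}
In the stable model the cylinder becomes a neighborhood $s_1s_2=t^{n_e}$ of a node, where $|s_i|=e^{-2\pi x_i/w_e}$.

Let $N$ be the weight of the cusp and put $\beta=4\pi/N$. The orbifold charts of $\CN$ along the singular fiber are as follows. Away from the nodes we use $u=t^{1/N}$ and a coordinate on $\Sigma$. At a node we use $(u_1,u_2)$, where $s_i=u_i^{Nn_e}$ and $t=(u_1u_2)^N$. Thus
\begin{equation}\label{charts}
|u|^2=e^{-\beta y},\qquad |u_i|^2=e^{-\beta x_i/h_e}.
\end{equation}

\section{Curvature operator of the local models}\label{models}

Convergence of functions, and the symbol $O(\cdot)$ applied to functions, always refer to all derivatives on compact sets. In (\ref{form}) the index $1$ stands for the base and the index $2$ for the fiber.

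\subsection{The curvature operator away from the zeros}

\begin{lemma}\label{away}
On a neighborhood of a point $p\in\HH\times\mathbb C$ consider a sequence of potentials
\[
\Phi=-\log y+B(\tau)+\delta\,(v^2/y+\eta\psi),
\]
where $\delta,\eta\to0^+$, $\delta/\eta\to\ell\in[0,1]$, $B\to0$ and $\psi\to\psi_\infty$. Assume that $\Box^2\psi_\infty(p)>3\ell/8$. Then, along any sequence of points tending to $p$, the form $dd^c\Phi$ is eventually negatively curved.
\end{lemma}

\begin{proof}
By the first change in (\ref{changes}) we may assume $z=0$ at the point considered. There the only non-zero derivatives of $v^2/y$ are those with exactly two fiber indices, and $(v^2)_{z\bar z}=-(v^2)_{zz}=1/2$. Hence
\[
g_{1\bar1}=\frac{1+o(1)}{4y^2},\qquad g_{2\bar2}=\delta\,\frac{1+O(\eta)}{2y},\qquad g_{1\bar2}=O(\delta\eta),\qquad g^{1\bar2}=O(\eta).
\]
So the form is K\"ahler, and the definition of the curvature tensor gives
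\begin{gather*}
R_{1\bar11\bar1}=\frac{1+o(1)}{8y^4},\qquad
R_{1\bar12\bar2}=\delta\,\frac{1+o(1)}{8y^3},\qquad
R_{2\bar22\bar2}=\frac{\delta\eta\,\Box^2\psi}{y^2}-\frac{\delta^2}{4y^2}+o(\delta\eta),\\
R_{1\bar11\bar2}=O(\delta\eta),\qquad R_{1\bar22\bar2}=O(\delta\eta),\qquad R_{1\bar21\bar2}=o(\delta).
\end{gather*}
The term $\delta^2/4y^2$ comes from $g^{1\bar1}|\Phi_{22\bar1}|^2$. The term of order $\delta$ in $R_{1\bar21\bar2}$ vanishes by (\ref{hess}). In (\ref{form}) replace $b$ by $b/\sqrt{\delta\eta}$ and $c$ by $c/\sqrt\delta$. The resulting quadratic forms converge to
\[
\frac{a^2}{8y^4}+\frac{\sqrt\ell\,ab}{4y^3}+\frac{\Box^2\psi_\infty-\ell/4}{y^2}\,b^2+\frac{|c|^2}{4y^3},
\]
which is positive definite when $\Box^2\psi_\infty>3\ell/8$.
\end{proof}

\subsection{The curvature operator near the zeros}
Let $\Psi(\tau,\zeta)$ satisfy $\Psi_{2\bar2}>0$. At a given point replace $\tau$ by a holomorphic normal coordinate of the hyperbolic metric, and set
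\[
S_{i\bar jk\bar l}=\Psi_{i\bar jk\bar l}-\Psi_{ik\bar2}\Psi_{2\bar j\bar l}/\Psi_{2\bar2}.
\]
Let $S_\Psi(\xi)$ be the associated quadratic form. Consider $\Phi=-\log y+B(\tau)+\delta\Psi$, where $\delta>0$ and the $C^4$ norm $\|B\|$ are small. Then $dd^c\Phi$ is K\"ahler, $g^{2\bar2}=1/(\delta\Psi_{2\bar2})+O(1)$, and the other entries of the inverse metric are bounded. Therefore
\[
R(\xi)=\Big(\frac1{8y^4}+O(\|B\|)\Big)a^2+\delta S_\Psi(\xi)+\delta\,O(\delta+\|B\|)\,|\xi|^2 .
\]
In particular $S_\Psi$ is a tensor. Let $\xi'$ be obtained from $\xi$ by setting $a=0$. Absorbing the mixed terms we get
\begin{equation}\label{adiabatic}
R(\xi)\geq\frac{a^2}{16y^4}+\delta\Big(S_\Psi(\xi')-C(\delta+\|B\|)|\xi'|^2\Big).
\end{equation}

For a positive function $\nu(y)$ put $\mu=-y\nu'/\nu$ and $\dot\mu=y\mu'$. Given $k\geq 2$, we call $\nu$ \textsl{admissible} if
\[
0<\mu\le1/k,\qquad -\mu(1-\mu)\le\dot\mu\le0.
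\]
Positive multiples of admissible functions are admissible.

\begin{lemma}\label{zero}
Let $z=\zeta^k$, let $\nu$ be admissible, and let $\Psi=v^2/y+\nu(y)|\zeta|^2$. If $\xi\ne0$ and $a=0$, then $S_\Psi(\xi)\geq0$. Equality is possible only if $k\geq3$, $\zeta=0$ and $c=0$.
\end{lemma}

\begin{proof}
Write $\xi=\mathbf u\otimes\bar{\mathbf e}+\mathbf e\otimes\bar{\mathbf u}$ with $\mathbf e$ tangent to the fiber. Then
\[
\tfrac12S_\Psi(\xi)=S(\mathbf u,\bar{\mathbf u},\mathbf e,\bar{\mathbf e})+\Re\,S(\mathbf u,\bar{\mathbf e},\mathbf u,\bar{\mathbf e}).
\]
We have $2v^2=|\zeta|^{2k}-\Re\zeta^{2k}$. The function $\Re\zeta^{2k}/y$ enters this expression only through the left side of (\ref{hess}). So we may discard it and take
\[
\Psi=e^{l_1}+e^{l_2},\qquad e^{l_1}=|\zeta|^{2k}/2y,\qquad e^{l_2}=\nu|\zeta|^2.
\]

At $\zeta=0$ we find $S_\Psi(\xi)=\nu(\mu-\dot\mu)|c|^2/2y^2+\Psi_{2\bar22\bar2}\,b^2$. The last coefficient is positive for $k=2$ and zero for $k\geq3$. This proves the lemma at $\zeta=0$.

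For $\zeta\neq0$ use the fiber coordinate $\log\zeta$, and take $\mathbf e=\zeta\partial_\zeta$. Put
\begin{gather*}
\lambda=k^2e^{l_1}+e^{l_2},\qquad p=k^2e^{l_1}/\lambda,\qquad q=1-p,\\
\sigma=\mathbf u(\log|\zeta|^2),\qquad w=\mathbf u(\log y),\qquad D=\mathbf u(l_1-l_2)=(k-1)\sigma-(1-\mu)w.
\end{gather*}
For the first term we have
\[
S(\mathbf u,\bar{\mathbf u},\mathbf e,\bar{\mathbf e})=\lambda\,(\log\lambda)_{\mathbf u\bar{\mathbf u}}
=\lambda\big((p+q(\mu-\dot\mu))|w|^2+pq|D|^2\big).
\]
In the normal coordinate, $(e^{l_i})_{\mathbf u\mathbf u}=E_ie^{l_i}$ with
\[
E_1=(k\sigma-w)^2-w^2,\qquad E_2=(\sigma-\mu w)^2-(\mu+\dot\mu)w^2.
\]
Since $\bar{\mathbf e}(\log\lambda)=kp+q$, the second term is the real part of
\[
S(\mathbf u,\bar{\mathbf e},\mathbf u,\bar{\mathbf e})=\lambda pq(k-1)(E_1/k-E_2)=\lambda pq\,(D^2+\kappa w^2),
\]
where $\kappa=(k-1)(\mu(1-\mu)+\dot\mu)-(1-\mu)^2$. Admissibility gives $-1\le\kappa\le0$. Adding the two terms,
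\[
S_\Psi(\xi)\geq2\lambda\big(2pq(\Re D)^2+(p^2+q\mu)|w|^2\big).
\]
The right side vanishes only if $w=0$ and $\Re\sigma=0$, that is, only if $\xi=0$.
\end{proof}

\begin{definition}\label{good}
Let $V'\subset V$ be open. A smooth function $\psi$ on $\pi^{-1}(V')\setminus Z$ is \textsl{good} if $\Box^2\psi>3/8$ and if near each point of $Z$, in suitable coordinates $(\tau,\zeta)$,
\[
\psi=-A\log|\zeta|^2+B(\tau)+\nu(y)|\zeta|^2+E(\tau,\zeta).
\]
Here $A$ is constant, $\nu$ is admissible, $B$ and $E$ are smooth, $E$ vanishes to order four along $Z$, and $E_{\zeta\bar\zeta\zeta\bar\zeta}>0$ on $Z$.
\end{definition}

The logarithmic term is pluriharmonic off $Z$. For a function with such a pole, $dd^c$ will always denote the smooth extension across $Z$ of the form computed off $Z$. Note that good functions with the same $A$ and $\nu$ remain good when they are glued by a partition of unity on $V$.

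\begin{proposition}\label{compact}
Let $\psi$ be good over $V'$, and let $F=\eps^2\psi+O(\eps^3)$, where the error is smooth across $Z$. Over any compact subset of $V'$, the form $\omega_V+\eps\theta+dd^cF$ is negatively curved for all small $\eps>0$.
\end{proposition}

\begin{proof}
Suppose that this fails at points $p_\eps\to p$ for a sequence $\eps\to0$. If $p\notin Z$, we contradict lemma \ref{away} with $\delta=\eta=\eps$.

Let $p\in Z$. Put
\[
r=\max\big(|\zeta(p_\eps)|,\ \eps^{1/(2k-2)}\big),\qquad \delta=\eps r^{2k},\qquad \eta=\eps r^{2-2k}\le1.
\]
Then $r\to0$, $\delta/\eta=r^{4k-2}$ and $\eps/r\le r^{2k-3}$. Discard the logarithmic term and replace $\zeta$ by $r\zeta$. Now $|\zeta(p_\eps)|\le1$, and the potential is $-\log y+B_\eps(\tau)+\delta\Psi'$, where $B_\eps=O(\eps^2)$ and
\[
\Psi'=v^2/y+\eta\big(\nu|\zeta|^2+r^2E_4+O(r^3+\eps/r)\big).
\]
Here $E_4$ is the quartic part of $E$. Pass to a subsequence along which $\eta$ and $\zeta(p_\eps)$ converge.

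If $\eta\to0$, then eventually $|\zeta(p_\eps)|=1$. Since $\Box^2|z|^{2/k}>0$, we contradict lemma \ref{away} with $\ell=0$.

Otherwise we use (\ref{adiabatic}). It gives unit matrices $\xi'$ with $a=0$ such that
\begin{equation}\label{bad}
S_{\Psi'}(\xi')\le C(\delta+\eps^2)=O(r^4)\quad\text{at }p_\eps.
\end{equation}
We may assume that $\xi'$ converges. Apply lemma \ref{zero} to $\Psi=v^2/y+\eta\nu|\zeta|^2$. It shows that $k\geq3$, that $\zeta(p_\eps)\to0$, and that $\xi'\to\pm\partial_\zeta\otimes\partial_{\bar\zeta}$. For $k\geq3$ we have $\eps/r\le r^3$, so
\[
S_{\Psi'}(\xi')=S_\Psi(\xi')+\eta r^2\big(E_{\zeta\bar\zeta\zeta\bar\zeta}(p)+o(1)\big).
\]
Since $S_\Psi(\xi')\geq0$, this contradicts (\ref{bad}).
\end{proof}

\subsection{The curvature operator along a singular fiber}
The next model is a case of the Calabi ansatz \cite{Ca}. For $s>0$ put
\[
\phi_\beta(s)=-\log\frac{1-e^{-\beta s}}{\beta}\quad(\beta>0),\qquad \phi_0(s)=-\log s.
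\]
Let $U,W$ be functions on a Riemann surface with local coordinate $z$. Assume that $\lambda_1=U_{z\bar z}$ and $\lambda_2=W_{z\bar z}$ are positive, and put $\kappa_i=(\log\lambda_i)_{z\bar z}$. Consider
\begin{equation}\label{calabi}
\Phi=\phi_\beta(y-U)+W.
\end{equation}
For $\beta>0$ this is smooth in the coordinate $u$ of (\ref{charts}), also at $u=0$.

\begin{lemma}\label{fiber}
Suppose that $m\lambda_1\kappa_1+\lambda_2\kappa_2>0$ on a compact set for all $m\in[0,m_0]$. Then for all small $\beta>0$ the form $dd^c\Phi$ is negatively curved over this set wherever $y-U\geq1/m_0$, including at $u=0$. This remains true, uniformly, after a small $C^4$ perturbation of $U$ and $W$.
\end{lemma}

\begin{proof}
Put $m=-\phi_\beta'(y-U)\in(0,m_0]$ and $m'=m+\beta$, so that $\phi_\beta''=mm'$. Put also
\[
\lambda=m\lambda_1+\lambda_2,\qquad q=\lambda_2/\lambda,\qquad \sigma=(\log(\lambda_1/\lambda_2))_{\bar z}.
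\]
Use $i\tau/2$ as the first coordinate. By adding a holomorphic function of $z$ to it we may assume $U_z=U_{zz}=0$ at the given point. There the metric is diagonal with entries $mm'$ and $\lambda$. Differentiating, we get $R_{1\bar21\bar2}=R_{1\bar11\bar2}=0$ and
\begin{gather*}
R_{1\bar11\bar1}=2(mm')^2,\qquad R_{1\bar12\bar2}=mm'\lambda_1(m+qm'),\qquad R_{1\bar22\bar2}=mm'\lambda_1q\sigma,\\
R_{2\bar22\bar2}=m\lambda_1\kappa_1+\lambda_2\kappa_2+m\lambda_1q|\sigma|^2+2mm'\lambda_1^2.
\end{gather*}
So (\ref{form}) is positive definite on $\{b=0\}$, and its minimum on $\{b=1\}$ is
\[
m\lambda_1\kappa_1+\lambda_2\kappa_2+\lambda_1^2\Big(2mm'-\frac{(m+qm')^2}2\Big)+m\lambda_1q|\sigma|^2\,\frac{m-qm'}{m+qm'}.
\]
This expression extends continuously to $m,\beta\geq0$, because the last fraction is bounded by one. For $\beta=0$ its last two terms are non-negative. By compactness it has a positive lower bound for small $\beta$, also after a small perturbation of $U$ and $W$.

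As $m\to0$ with $\beta>0$ fixed, the components $R_{1\bar11\bar1}$ and $R_{1\bar12\bar2}$, taken in a unitary frame, tend to $2$ and $\beta\lambda_1/\lambda_2$. Both limits are positive, so the conclusion holds at $u=0$ too.
\end{proof}

\subsection{The curvature operator at a node}
The last model interpolates between the ball ($\alpha=0$) and the bidisc ($\alpha=1$).

\begin{lemma}\label{node}
Let $0\le\alpha<1$, $r_i=|u_i|^2$ and $H=1-r_1-r_2+\alpha r_1r_2$. Then $dd^c(-\log H)$ is negatively curved on $\{r_1<1,\ r_2<1,\ H>0\}$.
\end{lemma}

\begin{proof}
We have $H^2g_{1\bar1}=(1-r_2)(1-\alpha r_2)$, and symmetrically for $g_{2\bar2}$. Put $P=H^2\sqrt{g_{1\bar1}g_{2\bar2}}$ and $P'=H^2|g_{1\bar2}|=(1-\alpha)\sqrt{r_1r_2}$. Then
\[
P^2=\big(H+(1-\alpha)r_1r_2\big)\big(\alpha H+1-\alpha\big).
\]
Using the Cauchy--Schwarz inequality for the first estimate, we get
\begin{equation}\label{PP}
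P-P'\geq\sqrt\alpha\,H,\qquad P^2-P'^2\geq H(\alpha H+1-\alpha)\geq H^2.
\end{equation}
Away from the origin $H<1$, and the last inequality is strict. In particular the form is K\"ahler.

Write $H=\langle\mathbf f,\mathbf f\rangle$, where $\mathbf f=(1,u_1,u_2,\sqrt\alpha\,u_1u_2)$ and the Hermitian form has signs $(+,-,-,+)$. At a given point let $\mathbf n$ be a unit vector orthogonal to $\mathbf f$ and to its derivatives $\mathbf f_1,\mathbf f_2$. It is a positive vector. Let $\sigma_{ik}=\langle\mathbf f_{ik},\mathbf n\rangle/\sqrt H$. After multiplying $\mathbf f$ by a holomorphic function and changing to suitable coordinates $w$ centered at the point,
\[
H=1-|w|^2+\big|\tfrac12\sigma(w,w)+O(|w|^3)\big|^2.
\]
Consequently
\[
R(\xi)=(\operatorname{tr}\xi)^2+|\xi|^2-\sigma_{ik}\overline{\sigma_{jl}}\,\xi^{i\bar j}\xi^{k\bar l}\geq(1-\|\sigma\|^2)|\xi|^2,
\]
where $\|\sigma\|=\max_{|w|=1}|\sigma(w,w)|$ is the operator norm of the symmetric form $\sigma$.

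In the coordinates $u_i$ we have $\sigma_{11}=\sigma_{22}=0$, so $\|\sigma\|=H^2|\sigma_{12}|/(P-P')$. The Gram determinant of $\mathbf f,\mathbf f_1,\mathbf f_2,\mathbf f_{12}$ is $\alpha$, and it also equals $H^4\det(g)\,|\sigma_{12}|^2$. Thus
\[
\|\sigma\|^2=\frac{\alpha H^4}{(P^2-P'^2)(P-P')^2}.
\]
This is $\alpha<1$ at the origin, and it is less than $1$ elsewhere by (\ref{PP}).
\end{proof}

\section{Curvature operator on $\CN$}\label{global}

The metric will have the form $\omega_V+\eps\theta+dd^cF$. We first choose data that do not depend on $\eps$, then we choose $\eps$, and finally the weights. Fix a smooth function $\chi:\mathbb R\to[0,1]$ with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$.

\subsection{A good function on $\CC$}

\begin{lemma}\label{spread}
Let $S$ be a connected translation surface without singular points, let $O\subset S$ be open and non-empty, and let $S'\subset S\setminus O$ be compact. There is $\psi\in C_c^\infty(S)$ with $\Delta^2\psi\geq0$ off $O$ and $\Delta^2\psi\geq1$ on $S'$.
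\end{lemma}

\begin{proof}
Let $\mathcal P$ be the convex cone of all $\psi\in C_c^\infty(S)$ with $\Delta^2\psi\geq0$ off $O$. Let $\Omega$ be the union of $O$ and of the sets $\{\Delta^2\psi>0\}$ for $\psi\in\mathcal P$.

Consider an embedded closed Euclidean disc with center in $\Omega$. By integrating an ordinary differential equation inward we find a radial function, singular at the center, which vanishes outside the disc and has $\Delta^2>0$ in the punctured open disc. Cut it off very near the center. If the center is not in $O$, add a large multiple of an element of $\mathcal P$ with $\Delta^2>0$ at the center. The result lies in $\mathcal P$, and it follows that the open disc lies in $\Omega$. Hence $\Omega=S$ by connectedness. Since $S'$ is compact, a finite sum of elements of $\mathcal P$ has the required properties.
\end{proof}

For each $k$ solve $\dot\mu=-\chi(y-2)\mu(1-\mu)$ with $\mu=1/k$ for $y\le3$. For large $y$ we get $\mu=c_k/(c_k+y)$ with $c_k>0$. So there is an admissible function $\nu_k$ with
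\[
\nu_k=C_ky^{-1/k}\ \text{ for }y\le3,\qquad \nu_k=1+c_k/y\ \text{ for large }y.
\]
Near a section of zeros of order $k-1$, put $\varrho=\nu_k(y)|\zeta|^2$ in the cusps and $\varrho=C_k(|z|^2/y)^{1/k}$ elsewhere. This is well defined by (\ref{changes}). Choose $\varrho_0>0$ so small that $\{\varrho\le\varrho_0\}$ is a disjoint union of disc bundles over $V$, and that on each $\Sigma$ the sets $\{|\zeta|^2\le\varrho_0\}$ are disjoint discs in $\{x<1\}$.

On functions of $s=-\log\varrho$ the operator $\Delta$ equals $e^{ks}\partial_s^2$, up to a positive factor depending on $\tau$. Choose a smooth function of $s$ which vanishes for $s\le-\log\varrho_0$, has positive second derivative for larger $s$, and eventually equals $e^{(k-1)s}+4e^{(k-2)s}$. Multiply it by $e^{-ks}$ and integrate twice. We obtain a function $g_k(\varrho)$ which vanishes for $\varrho\geq\varrho_0$ and satisfies
\begin{equation}\label{gk}
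\begin{gathered}
\Delta^2g_k(\varrho)>0\quad\text{for }0<\varrho<\varrho_0,\\
g_k(\varrho)=\varrho+\varrho^2-A_k\log\varrho+\text{const}\quad\text{for small }\varrho.
\end{gathered}
\end{equation}

Let $O=\{\varrho<\varrho_0/2\}$. At each cusp let $O_\Sigma\subset\Sigma$ be a union of small discs about the zeros which lies in $O$ for all large $y$. Apply lemma \ref{spread} to the components of $\{x<3\}\setminus Z$. We get a function $\psi_\Sigma$, compactly supported in this set, with $\Delta^2\psi_\Sigma\geq0$ off $O_\Sigma$ and $\Delta^2\psi_\Sigma\geq1$ on $\{x\le2\}\setminus O_\Sigma$.

\begin{proposition}\label{exists}
For every sufficiently large $K$ there is a good function $\psi$ on $\CC\setminus Z$ with $A=KA_k$ and $\nu|\zeta|^2=K\varrho$.
\end{proposition}

\begin{proof}
Deep in a cusp consider
\[
\psi_1=\tfrac12\chi(x_1)\chi(x_2)(x_1x_2/y)^2+C\psi_\Sigma .
\]
The first summand has $\Box^2=3/4$ where $x_1,x_2\geq2$. On $\{x\le2\}$ its $\Delta^2$ is bounded independently of $y$. So for large $C$ we have $\Box^2\psi_1>3/8$ off $O$, and $\Delta^2\psi_1$ is bounded on $O$.

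On any fiber, lemma \ref{spread} gives a function which vanishes near $Z$ and has $\Box^2>3/8$ off $O$. It extends to nearby fibers with the same properties. We use finitely many of these over the remaining compact part of $V$, and glue by a partition of unity on $V$. This gives $\psi_1$ on all of $\CC$, vanishing near $Z$, with $\Box^2\psi_1>3/8$ off $O$.

On $O$ the function $\Delta^2g_k(\varrho)$ has a positive lower bound, locally over $V$ and uniformly in the cusps. Hence $\psi=\psi_1+Kg_k(\varrho)$ is good for large $K$, by (\ref{gk}).
\end{proof}

\subsection{The metric in a cusp}
We now construct the functions $U$ and $W$ of (\ref{calabi}). Choose $C$, and then $K$, so large that proposition \ref{exists} holds and that at every cusp
\[
W_1=\chi(x)e^{-x}+C\psi_\Sigma+Kg_k(|\zeta|^2)
\]
satisfies $\Delta^2W_1>0$ on $\Sigma\setminus Z$. On $\{x\le4\}$ put $W_0=\frac12C_1x^2+W_1$.

For large $C_1$, the form $dd^cW_0$ is a smooth metric of negative curvature on $\{x\le4\}$. Indeed, near a zero its density in the coordinate $\zeta$ is
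\[
K+4K|\zeta|^2+\tfrac14C_1k^2|\zeta|^{2k-2},
\]
whose logarithm is strictly subharmonic. On the remaining compact set the claim is the inequality $(C_1+\Delta W_1)\Delta^2W_1>|\nabla\Delta W_1|^2$.

We also take $C_1>h_e^2$ for all $e$. On $\{3\le x\le4\}$ the function $\log W_0''=\log(C_1+e^{-x})$ is convex and strictly decreasing. So we can extend $W_0$ along each end of $\Sigma$, as a function of $x$, in such a way that $\log W_0''$ is convex and
\[
W_0=\tfrac12h_e^2x^2+a_ex+d_e\qquad\text{for }x\geq L.
\]
Here $L>4$ is a large constant and $e$ is the cylinder containing the end. We use the same extension at the two ends of $e$.

Put $\eps_e=\eps-\eps^2a_e/h_e$, and on the cylinder $e$ put
\[
\Phi_e=-\log(y+\eps_ex_1x_2)+\eps^2d_e.
\]
With $x=x_1$ or $x=x_2$, it follows from (\ref{x1x2}) that
\begin{equation}\label{split}
\Phi_e=\phi_0(y-U_e)+W_e-\eps h_ex,
\end{equation}
where
\[
U_e=\frac{\eps_ex^2}{1+\eps_eh_ex},\qquad W_e=\eps h_ex+\eps^2d_e-\log(1+\eps_eh_ex).
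\]
Both $\log U_e''$ and $\log W_e''$ have positive second derivative. For $x\geq L$ we have $W_e=\eps^2W_0+O(\eps^3)$.

\textsl{The function $W$.} For $x\geq3$ define $\widehat W$ by $\widehat W''=W_e''W_0''/h_e^2$ and by $\widehat W=W_e$ for $x\geq L$. Then $(\log\widehat W'')''>0$ and $\widehat W=\eps^2W_0+O(\eps^3)$. Put
\[
W=\eps^2W_0+\chi(x-2)(\widehat W-\eps^2W_0).
\]
For small $\eps$, the form $dd^cW$ is a metric of negative curvature on all of $\Sigma$.

\textsl{The function $U$.} Let $\chi_0$ be a cut-off function which is supported in $O_\Sigma$ and equals $1$ near the zeros. Put
\[
U=\eps x^2+\chi(x)(U_e-\eps x^2)+\eps^2Kc_k\chi_0|\zeta|^2=\eps x^2+\eps^2U_0+O(\eps^3).
\]
For small $\eps$ the form $dd^cU$ is positive. For $x\geq2$ the function $U_0$ is a cubic polynomial in $x$.

We check the hypothesis of lemma \ref{fiber}. We have $\kappa_1\geq0$ on $\{x\geq2\}$. We also have $\kappa_1\geq0$ near the zeros, where $\lambda_1=\frac12\eps k^2|\zeta|^{2k-2}+\eps^2Kc_k$. On the remaining compact set $\lambda_1\kappa_1=O(\eps^2)$, while $\lambda_2\kappa_2/\eps^2$ has a positive lower bound. So there is $m_0>0$, \textsl{independent of $\eps$}, such that
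\begin{equation}\label{hyp}
m\lambda_1\kappa_1+\lambda_2\kappa_2>0\quad\text{on }\Sigma\quad\text{for }0\le m\le m_0.
\end{equation}

Choose $y_0>1+1/m_0$, independent of $\eps$, so large that $h_ey_0>2L+4$ for all $e$ and that $\nu_k=1+c_k/y$ for $y\geq y_0$. Over $\{y\geq y_0\}$ define
\begin{equation}\label{F0}
F_0=\begin{cases}\phi_0(y-U)+W+\log y-\eps x^2/y&\text{where }x\le L+2,\\
\Phi_e+\log y+\eps x_1x_2/y&\text{where }x_1,x_2\geq L+1.\end{cases}
\end{equation}
The two formulas agree on the overlap by (\ref{x1x2}) and (\ref{split}). The form $\omega_V+\eps\theta+dd^cF_0$ has the potential (\ref{calabi}), with $\beta=0$, in the first region. It has the potential $\Phi_e$ in the second.

Expanding in $\eps$, we get $F_0=\eps^2\psi_0+O(\eps^3)$ with an error that is smooth across $Z$. In the two regions, respectively,
\[
\psi_0=W_0+\frac{U_0}y+\frac{x^4}{2y^2},\qquad \psi_0=\frac{x_1^2x_2^2}{2y^2}+\frac{a_ex_1x_2}{h_ey}+d_e.
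\]
We have $\Delta^2W_0\geq0$ everywhere, with strict inequality on $\{x\le2\}$. We have $\Delta^2U_0\geq0$ outside a compact subset of $\{x\le2\}\setminus Z$. So after increasing $y_0$ we have $\Box^2\psi_0\geq3/4$. Near $Z$,
\[
\psi_0=-KA_k\log|\zeta|^2+\text{const}+K\nu_k|\zeta|^2+\Big(K|\zeta|^4+\tfrac12C_1x^2+\frac{x^4}{2y^2}\Big).
\]
Thus $\psi_0$ is good, with the same $A$ and $\nu$ as the function $\psi$ of proposition \ref{exists}.

\subsection{Gluing}

\begin{proof}[Proof of (1) and (2) in theorem \ref{main}]
Define $F=\eps^2\psi$ outside the regions $\{y\geq y_0\}$, and in each of them put
\begin{equation}\label{glue}
F=\eps^2\psi+\chi(y-y_0)(F_0-\eps^2\psi).
\end{equation}
Let $V_0\subset V$ be the compact set obtained by removing the regions $\{y>y_0+3\}$. By proposition \ref{compact}, the form $\omega_V+\eps\theta+dd^cF$ is negatively curved over $V_0$ for small $\eps$. Fix such an $\eps$, small enough that the constructions above are valid and that $U<1$ on $\{x\le L+2\}$.

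We now deform $F_0$ so that the metric extends over the singular fiber. Let $\beta=4\pi/N$ be small. On the cylinder $e$ put $l=1/(\eps_eh_e)$ and
\[
r_i=e^{-\beta(x_i+l)/h_e},\qquad \alpha=1-(\beta l/h_e)^2,\qquad H=1-r_1-r_2+\alpha r_1r_2.
\]
Then $0\le\alpha<1$, and
\[
\frac H{r_1r_2}=\big(e^{\beta(x_1+l)/h_e}-1\big)\big(e^{\beta(x_2+l)/h_e}-1\big)-(\beta l/h_e)^2>0.
\]
Define $\Phi_e^\beta=-\log(\eps_eh_e^2\beta^{-2}H)+\eps^2d_e$. By (\ref{charts}), $r_i$ is a constant multiple of $|u_i|^2$. So by lemma \ref{node} the form $dd^c\Phi_e^\beta$ is smooth and negatively curved in the orbifold chart of the node, including on the axes.

The splitting (\ref{split}) persists. With $x=x_1$ we have $\Phi_e^\beta=\phi_\beta(y-U_e^\beta)+W_e^\beta-\eps h_ex$, where
\[
U_e^\beta=\frac{x-l}{h_e}+\frac1\beta\log\frac{1-\alpha r_1}{1-r_1},\qquad
W_e^\beta=\eps h_ex+\eps^2d_e-\log\frac{\eps_eh_e^2(1-r_1)}\beta .
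\]
The same holds for $x=x_2$. These are functions of $x$ alone, and they tend to $U_e$ and $W_e$ as $\beta\to0$. Put
\begin{align*}
U^\beta&=U+\chi(x-L+1)(U_e^\beta-U_e),\\
W^\beta&=W+\chi(x-L+1)(W_e^\beta-W_e).
\end{align*}
Define $F_\beta$ as in (\ref{F0}), using $\phi_\beta$, $U^\beta$, $W^\beta$ and $\Phi_e^\beta$. The two formulas again agree on the overlap. Finally use $F_\beta$ in place of $F_0$ in (\ref{glue}), with the appropriate $\beta$ at each cusp.

Over $V_0$ this is an arbitrarily small perturbation when the weights are large, so the form stays negatively curved. Over $\{y\geq y_0+2\}$ there are two regions. Where $x_1,x_2\geq L+1$, the potential is $\Phi_e^\beta$, which we have just treated. Where $x\le L+2$, the potential is $\phi_\beta(y-U^\beta)+W^\beta$. The logarithmic poles of $W^\beta$ can be discarded locally, so (\ref{hyp}) and lemma \ref{fiber} apply. Hence the form extends to a negatively curved orbifold K\"ahler form on $\CN$.
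\end{proof}

\subsection{Smooth covers}\label{covers}
A compact Riemannian orbifold of non-positive curvature is developable \cite[III.$\mathcal G$]{BH}. So $\CN=\widetilde Y/\Pi$, where $\widetilde Y$ is a Hadamard manifold. The group $\Pi$ is the quotient of $\pi_1(\CC)$ by the $N_c$-th powers of the meridians of the components of the singular fibers.

\begin{proof}[End of the proof of theorem \ref{main}]
Assume that $(X,\varphi)$ is balanced. Then all the exponents $n_e$ at a cusp $c$ have a common value $n_c$. Let $M$ be a large common multiple of the $n_c$, and take $N_c=M/n_c$. Let $P_c\in\Gamma$ generate the cusp subgroup, and let $\Lambda$ be the quotient of $\Gamma$ by the normal closure of the elements $P_c^{N_c}$. Then $\Lambda$ is a cocompact Fuchsian group in which $P_c$ has order $N_c$. Since $P_c^{N_c}$ is a product of $M$-th powers of Dehn twists, $\Lambda$ acts on $H_1(X,\ZZ/M)$. A section in $Z$ gives a splitting and a surjection
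\[
\pi_1(\CC)=\pi_1(X)\rtimes\Gamma\longrightarrow G:=H_1(X,\ZZ/M)\rtimes\Lambda .
\]

At a node, the meridians $T_1,T_2$ of the two branches commute with the core curve $\gamma$ of the cylinder, and $T_1=T_2\gamma^{\pm n_c}$. The meridian of the component that meets the chosen section is $P_c$. The singular fiber is connected, so by induction the $N_c$-th powers of all its meridians die in $G$. We obtain a surjection $\Pi\to G$.

The local group at the node is $\ZZ/N_c\times\ZZ/M$, generated by $T_2$ and $\gamma$. The image of $T_2$ in $\Lambda$ has order $N_c$. The curve $\gamma$ is non-separating because $\int_\gamma\varphi\neq0$, so it has order $M$ in $H_1(X,\ZZ/M)$. Hence all local groups inject into $G$.

The group $G$ contains $\Lambda$ with finite index, so it has torsion free subgroups of finite index. The preimage in $\Pi$ of any such subgroup acts freely on $\widetilde Y$. The quotient is a smooth compact surface. Its Ricci curvature is negative, so it is projective.
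\end{proof}

Let $\Pi_0$ be the kernel of $\Pi\to G$. The quotient of $\Pi$ by the image of $\pi_1(X)$ is $\Lambda$. So $\Pi_0$ has finite index in that image, and it is finitely generated.

\section{Holomorphic maps into the ball}\label{maps}

In this section $(X,\varphi)$ is the double regular pentagon. It has genus two and one double zero. By \cite{Ve} its projective Veech group is the $(2,5,\infty)$ triangle group. Every periodic direction has two cylinders of equal modulus. The stabilizer of the direction is generated by the hyperelliptic involution $\iota$ and the product $P$ of the two Dehn twists.

Fix one such $P$. Let $\Gamma$ consist of the affine maps that act on $H_1(X,\ZZ/7)$ as a power of $P$. This group is torsion free, because finite order mapping classes act faithfully on $H_1(X,\ZZ/7)$ and none has order $7$ in genus two. It contains no conjugate of an element $\iota P^j$, since these are not unipotent modulo $7$. So $\Gamma$ defines a Veech fibration. All $n_c$ are $1$ or $7$, and $n_{c_0}=1$ at the cusp $c_0$ of $P$.

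We use the notation of subsection \ref{covers}, with $M$ a large multiple of $7$ which is \textsl{not divisible by $3$}. We first treat the orbifold itself.

\begin{lemma}\label{orb}
For any $\rho:\Pi\to\PU$, every $\rho$-equivariant holomorphic map $f:\widetilde Y\to\BB$ has rank at most one.
\end{lemma}

\begin{proof}
Suppose that $f$ has rank two somewhere. The pull-back $f^*K_{\BB}$ is an orbifold line bundle on $\CN$. Let $d$ be its degree on a smooth fiber. The bundle $K_{\BB}$ has positive curvature and $f$ is not constant on a general fiber, so $d>0$. The Jacobian of $f$ is a non-zero map from $f^*K_{\BB}$ to the canonical bundle, which has degree $2$ on a smooth fiber. Hence $d\in\{1,2\}$.

The fiber over $c_0$ is irreducible with two nodes, so its normalization is $\mathbb P^1$. It is homologous to a smooth fiber in the underlying space. So the integral of the Chern form $f^*c_1(K_{\BB})$ over it is also $d$. Let $T\in\Pi$ be a meridian of this fiber. Let $\widetilde\Sigma\subset\widetilde Y$ be the curve fixed by $T$, and let $\Pi_\Sigma$ be the stabilizer of $\widetilde\Sigma$. Then $\Pi_\Sigma$ normalizes $\langle T\rangle$, the quotient $\widetilde\Sigma/\Pi_\Sigma$ is $\mathbb P^1$, and $f$ is not constant on $\widetilde\Sigma$. Since $n_{c_0}=1$, the stabilizer of a point of $\widetilde\Sigma$ is $\ZZ/M$ or $(\ZZ/M)^2$, and it is generated by conjugates of $T$.

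Suppose that $\rho(T)=1$. The group $\Pi_\Sigma$ is generated by these point stabilizers, because $\mathbb P^1$ is simply connected. So $f|_{\widetilde\Sigma}$ descends to $\mathbb P^1$ and is constant, a contradiction.

Suppose that $\rho(T)\neq1$. Then $f(\widetilde\Sigma)$ lies in the fixed set of $\rho(T)$. This set must be a complex geodesic $\mathbb L$, and it is preserved by $\rho(\Pi_\Sigma)$. Let $\mathcal N^*$ be its conormal bundle. The Chern forms of the invariant metrics on $\mathbb L$ satisfy
\begin{equation}\label{prop}
c_1(K_{\mathbb L})=2c_1(\mathcal N^*),\qquad c_1(K_{\BB})=3c_1(\mathcal N^*).
\end{equation}
The $M$-th power of $f^*\mathcal N^*$ descends to a line bundle on $\mathbb P^1$ of degree $Md/3$. This is not an integer, a contradiction.
\end{proof}

Lemma \ref{orb} need not pass to an arbitrary finite cover. The next lemma selects covers to which it does pass.

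\begin{lemma}\label{generic}
Let $G$ act by automorphisms on an affine variety $\mathcal X$. Then $G$ has a torsion free subgroup $G'$ of finite index with the same fixed points in $\mathcal X$ as $G$.
\end{lemma}

\begin{proof}
The group $G$ acts properly and cocompactly on $\HH$, through $\Lambda$. Let $\mathcal A$ be the set of its finitely generated torsion free subgroups of infinite index. Each $A\in\mathcal A$ is a free Fuchsian group of the second kind. So there is an open interval $I\subset\partial\HH$ whose $A$-translates are disjoint.

\textbf{Claim}: if $A\in\mathcal A$, if $g\in G$, and if $G_0$ is a normal subgroup of finite index, then $\langle A,g'\rangle\in\mathcal A$ for some $g'\in gG_0$.

Choose hyperbolic elements $s,t\in G_0$ whose attracting and repelling points satisfy $s^+,t^-\in I$, $s^+\neq t^-$ and $gt^+\neq s^-$. Let $I_+,I_-\subset I$ be small disjoint closed intervals about $s^+$ and $t^-$. For large $j$, the element $g'=s^jgt^j$ maps the complement of $I_-$ into $I_+$. By ping-pong, $\langle A,g'\rangle=A*\ZZ$, and the translates of $I\setminus(I_+\cup I_-)$ under this group are disjoint. This proves the claim.

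Since $\mathcal X$ is Noetherian, we can choose $A\in\mathcal A$ whose fixed set $\mathcal X^A$ is minimal. Let $p\in\mathcal X^A$ have a finite $G$-orbit, and let $G_0$ be the kernel of the action on this orbit. For any $g\in G$, the element $g'$ of the claim fixes $p$ by minimality. Hence $g$ fixes $p$. It therefore suffices to find a torsion free subgroup $G'\supset A$ of finite index.

By Scott's theorem \cite{Sc}, every finitely generated subgroup of a surface group is closed in the profinite topology. The same then holds for $G$. So the closure $\overline A$ of $A$ in the profinite completion $\widehat G$ is a free profinite group, and in particular it is torsion free. The group $G$ has finitely many conjugacy classes of non-trivial torsion elements. Their $\widehat G$-conjugates form a compact set disjoint from $\overline A$. Some open subgroup containing $\overline A$ is disjoint from this set, and we let $G'$ be its intersection with $G$.
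\end{proof}

\begin{proof}[Proof of theorem \ref{noball}]
Let $\mathcal X$ be the character variety of the finitely generated group $\Pi_0$ in $\mathrm{PGL}_3(\mathbb C)$. The group $G=\Pi/\Pi_0$ acts on it. Let $G'$ be given by lemma \ref{generic}, let $\Pi'$ be its preimage in $\Pi$, and let $Y=\widetilde Y/\Pi'$. By subsection \ref{covers}, $Y$ is a smooth projective surface with a metric as in theorem \ref{main}. It fibers over a curve of genus at least two, with general fiber of genus $M^4+1$. So its Euler number is at least $4M^4$, and varying $M$ gives infinitely many surfaces.

Let $\rho:\Pi'\to\PU$ be a homomorphism. Suppose that $f$ is a $\rho$-equivariant holomorphic map which has rank two somewhere. Then the pull-back of the volume form of $\BB$ has positive integral over $Y$.

We first show that $\rho(\Pi')$ is Zariski dense. If not, it preserves a proper totally geodesic submanifold or fixes a point of $\partial\BB$. In the first case $f$ is equivariantly homotopic to a map into that submanifold. In the second case the K\"ahler form has an invariant primitive. In both cases the integral would vanish.

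The normal subgroup $\rho(\Pi_0)$ is therefore trivial or Zariski dense. If it were trivial, $f$ would descend to the compact fibers of $Y$ and would be constant on them. So it is Zariski dense.

The character of $\rho|_{\Pi_0}$ is fixed by $G'$, and hence by $G$. So for each $g\in\Pi$ there is a unique $\hat\rho(g)\in\mathrm{PGL}_3(\mathbb C)$ with
\[
\rho(ghg^{-1})=\hat\rho(g)\rho(h)\hat\rho(g)^{-1}\qquad\text{for all }h\in\Pi_0.
\]
By uniqueness, $\hat\rho$ is a homomorphism extending $\rho$. Its image normalizes the real Zariski closure $\PU$ of $\rho(\Pi_0)$, so it lies in $\PU$.

The maps $f$ and $\hat\rho(g)^{-1}\circ f\circ g$ are harmonic, and they are equivariant for the same Zariski dense representation of $\Pi'\cap g^{-1}\Pi'g$. By the uniqueness of equivariant harmonic maps \cite{Co} they are equal. Thus $f$ is $\hat\rho$-equivariant, which contradicts lemma \ref{orb}.

Finally, suppose that $Y$ has a map of non-zero degree to a closed complex hyperbolic surface. It is homotopic to a harmonic map, which has real rank four somewhere. By \cite{Siu} this map is holomorphic or antiholomorphic. Its lift to $\widetilde Y$, composed with complex conjugation if necessary, contradicts the first assertion.
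\end{proof}

\begin{remark}
The metric of theorem \ref{main} cannot in general be obtained by smoothing an exact complex hyperbolic cone metric along $Z$ and the singular fibers. For the double pentagon, suppose that such a metric exists, with cone angles $2\pi a$ along $Z$ and $2\pi b_c>0$ along the fiber over $c$. The conormal bundle of $Z$ has degree $|\chi(V)|/6$, where $\chi(V)$ is the Euler characteristic. Integrating the first identity of (\ref{prop}) over the singular fiber and over $Z$ gives
\[
3-a-4b_c/n_c=8b_c/n_c,\qquad |\chi(V)|-\sum_cb_c=a\,|\chi(V)|/3.
\]
These equations force $\sum_cn_c=4|\chi(V)|$. But $\sum_cn_c$ is the index of $\Gamma$ in the $(2,5,\infty)$ triangle group, which is $\frac{10}3|\chi(V)|$.
\end{remark}

\begin{remark}
Two questions remain open here. Theorem \ref{noball} concerns $Y$ itself, and we do not claim its conclusion for all finite covers of $Y$. For a Veech surface that is not balanced, theorem \ref{main} gives a negatively curved K\"ahler Hadamard manifold with a discrete cocompact group $\Pi$ of holomorphic isometries, but we have not shown that $\Pi$ is virtually torsion free.
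\end{remark}

\end{document}
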